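# Near-optimal deterministic 2-ruling sets, faster maximal matching, and network decomposition in O(log² n) rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We improve the three main theorems of Ghaffari and Grunau (FOCS 2024) on deterministic algorithms in the LOCAL model.

- We compute a **2-ruling set** in $O(\log n\,(\log\log n)^2)$ rounds, which is optimal up to a factor $O((\log\log n)^3)$. Previously, $\tilde O(\log n)$ rounds gave only an $O(\log\log n)$-ruling set.
- We compute a **maximal matching** in $\tilde O(\log^{8/5}n)$ rounds, improving on $\tilde O(\log^{5/3}n)$.
- We compute a **network decomposition** with $O(\log n)$ colors and strong diameter $O(\log n)$ in $O(\log^2 n)$ rounds, and a **maximal independent set** in $O(\log^{5/3}n)$ rounds. These two bounds remove all the $\log\log n$ factors from the previous ones.

## 1. Results and previous work

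The network is a simple $n$-node graph $G=(V,E)$. Nodes have distinct identifiers in $\{1,\dots,N\}$, where $N=n^{O(1)}$ is known to all nodes. Communication is synchronous, and messages and local computation are unrestricted. All our algorithms are deterministic. The notation $\tilde O$ hides powers of $\log\log n$.

A *$k$-ruling set* is an independent set that has a member within distance $k$ of every node. A 1-ruling set is a maximal independent set (MIS).

**Theorem 1.** A 2-ruling set can be computed in $O(\log n\,(\log\log n)^2)$ rounds.

Awerbuch, Goldberg, Luby and Plotkin [AGLP89] computed an $O(\log n)$-ruling set in $O(\log n)$ rounds. Ghaffari and Grunau [GG24] computed an $O(\log\log n)$-ruling set in $\tilde O(\log n)$ rounds. To our knowledge, the best bound in terms of $n$ for 2-ruling sets in general graphs was the MIS bound $\tilde O(\log^{5/3}n)$ of [GG24]. Recent work [BMU25, BLMU26] treats trees, graphs of high girth and graphs of low arboricity. Every deterministic 2-ruling set algorithm needs $\Omega(\log n/\log\log n)$ rounds [BBKO22].

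**Theorem 2.** A maximal matching can be computed in $O(\log^{8/5}n\,(\log\log n)^{4/5})$ rounds. A constant-factor approximation of a maximum matching can be computed in $\tilde O(\log^{6/5}n)$ rounds.

The previous bounds were $\tilde O(\log^{5/3}n)$ [GG24] and $\tilde O(\log^{4/3}n)$ [GG23], respectively. The first is still reported as the fastest known in [D26].

**Theorem 3.** In $O(\log^2 n)$ rounds one can color $V$ with $O(\log n)$ colors so that every connected component of the subgraph induced by a color class has diameter $O(\log n)$.

The first polylogarithmic deterministic bound is due to Rozhoň and Ghaffari [RG20], and the best was $\tilde O(\log^2n)$ [GG24]. Theorem 3 matches the round complexity of the classical randomized constructions [LS93, EN16].

**Theorem 4.** An MIS can be computed in $O(\log^{5/3}n)$ rounds.

The previous bound was $\tilde O(\log^{5/3}n)$ [GG24]; see also [KS26]. By the standard reduction [Lub86, Lin92], Theorem 4 also applies to $(\deg+1)$-list vertex coloring and $(2\deg-1)$-list edge coloring. We do not lower the exponent $5/3$ for MIS or for coloring.

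### The new ideas

*Decomposition.* We perturb cluster weights by small multiplicative noise. A scale-invariant potential then drops by a constant factor per step, so each step needs only constant accuracy.

*Ruling sets.* Fast deterministic sampling loses a small polynomial factor. A node whose radius-2 ball is large, in a suitable measure, can absorb this loss and is dominated directly. Around the other nodes, the same sampling builds radius-1 clusters with small overlap. These clusters make all later sampling cheaper.

*Matching.* Fischer's method [Fis17] rounds values of size at least $2^{-L}$ in $O(L^2)$ rounds, apart from $\log^*$ terms. It uses $L$ halving steps along alternating paths of length $t=\Theta(L)$, and each step loses a fraction $O(1/t)$. We spread the path endpoints evenly and measure the loss with a quadratic potential. The loss becomes $O(1/t^2)$, so $t=\Theta(\sqrt L)$ suffices.

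We reuse several known ideas: clustering by head starts [MPX13, GGHIR23], rounding inside clusters [GG23], and the two-call recursion of [GG24].

## 2. Preliminaries

We assume that $N$ exceeds a large absolute constant, and $\log$ denotes the base-2 logarithm. Distances are measured in $G$ unless stated otherwise. Nodes deleted from a subproblem continue to compute and to relay messages. For a vector $x$ and a set $A$, we write $x(A)=\sum_{a\in A}x_a$.

We use three published results.

**Fact A (local rounding; [FGGKR23, Lemma 2.5], as restated in [GG24, Section 2.2]).** Let the vertices of a multigraph have distinct identifiers of size $N^{O(1)}$, and let each choose a label from a finite set. Let a utility $\mathbf u$ and a cost $\mathbf c$ be sums of nonnegative, locally known terms. Each term depends on the label of one vertex or on the labels at the ends of one edge.

Suppose each vertex has a distribution on labels with all probabilities at least $\eta$. Suppose the expectations under independent sampling satisfy $\bar{\mathbf u}-\bar{\mathbf c}\ge0.1\,\bar{\mathbf u}$. Then labels with
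$$\mathbf u-\mathbf c\ge0.9(\bar{\mathbf u}-\bar{\mathbf c})$$
can be found in $O(\log^2(1/\eta)+\log(1/\eta)\log^*N)$ rounds on the multigraph.

If only a cost is given, Fact A finds labels with $\mathbf c\le2\bar{\mathbf c}$. To see this, give each term a constant utility equal to twice its expectation.

**Fact B [SW10].** If every radius-$k$ ball of a graph has independence number bounded by a fixed polynomial in $k$, then an MIS can be found in $O(\log^*N)$ rounds.

**Fact C (Bernstein's inequality).** If $X$ is a sum of independent variables in $[0,\eta]$ and has mean $\mu$, then for $a>0$,
$$\Pr[|X-\mu|\ge a]\le2\exp\!\Big(-\frac{a^2}{\eta(2\mu+2a/3)}\Big).$$

**Definition.** An *$(r,B)$-clustering* of an induced subgraph $H$ of $G$, where $r\ge1$, is a partition of $V(H)$ into clusters with two properties.

1. Each cluster has a leader, which is a node of $G$ within distance $r$ of all its members.
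2. Every closed neighborhood in $H$ meets at most $B$ clusters.

A leader need not belong to its cluster or to $H$. Hence an $(r,B)$-clustering restricts to an $(r,B)$-clustering of every induced subgraph of $H$.

## 3. Steering a potential

Consider a process with steps $t=0,\dots,T-1$. In each step every node $v$ chooses a sign $\xi_v\in\{-1,1\}$, and the signs determine the next state. The state after $t$ steps has a potential $\Phi_t\ge0$. For $t<T$ it also determines a polynomial
$$Q_t(\xi)=a+\sum_vb_v\xi_v+\sum_{u\ne v}c_{uv}\xi_u\xi_v\qquad(c_{uv}=c_{vu})$$
and a symmetric nonnegative matrix $W_t$ indexed by $V$. Write $\|W_t\|$ for the sum of its entries. Expectations refer to independent uniform signs, so $\mathbb EQ_t=a$.

**Lemma 5.** Fix constants $C\ge1$ and $\varepsilon>0$, and let $\rho\ge1/2$. Suppose that the following always hold.

- (a) $\Phi_{t+1}\le Q_t(\xi)$ for every $\xi$, and $\mathbb EQ_t\le\rho\Phi_t$.
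- (b) $|c_{uv}|\le W_t(u,v)$, and $\|W_t\|\le C\Phi_t$.
- (c) $W_{t+1}\le CW_t$ entrywise.
- (d) $W_t(u,v)=0$ when $\operatorname{dist}(u,v)>r$. In $O(r)$ rounds per step, each $v$ can learn $b_v$ and its rows of $c$ and $W_t$.

Then signs giving $\Phi_T\le(\rho+\varepsilon)^T\Phi_0$ can be chosen in $O(r(T+\log\log N))$ rounds.

*Proof.* We use weighted defective colorings and conditional expectations, as in [Kuh09, KS18, GK21]. Condition (c) lets us reuse colorings, which avoids a $\log^*N$ factor per step.

Let $q$ be a large constant power of two and put $q_j=q^{2^j}$. Let $J=O(\log\log N)$ be least with $q_J^2\ge N$. We maintain colorings $\chi_0,\dots,\chi_J$ of $V$, where $\chi_j$ has $q_j^2$ colors and $\chi_J$ is given by the identifiers.

At the start of step $t$ we recompute $\chi_j$ from $\chi_{j+1}$ for every $j<J$ with $2^j\mid t$, in decreasing order of $j$. There are at most $2T+J$ recomputations in total.

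A recomputation works as follows. Identify the $q_j^4$ colors of $\chi_{j+1}$ with the polynomials of degree at most 3 over $\mathbb F_{q_j}$. Let $f_v$ be the polynomial of $v$. Node $v$ picks the $\alpha\in\mathbb F_{q_j}$ that minimizes
$$\sum_{u:\ f_u\ne f_v,\ f_u(\alpha)=f_v(\alpha)}W_t(u,v)$$
and sets $\chi_j(v)=(\alpha,f_v(\alpha))$. This takes $O(r)$ rounds. Distinct polynomials agree at no more than three points. So the ordered pairs that differ under $\chi_{j+1}$ and agree under $\chi_j$ have total $W_t$-weight at most $3\|W_t\|/q_j$.

To choose the signs, process the $q^2$ classes of $\chi_0$ in order. Node $v$ picks $\xi_v$ so that
$$\xi_v\Big(b_v+2\sum_{u:\ \chi_0(u)<\chi_0(v)}c_{uv}\xi_u\Big)\le0.$$
This takes $O(r)$ rounds. Summing over $v$ gives $Q_t(\xi)\le\mathbb EQ_t+Z_t$, where $Z_t$ is the $W_t$-weight of the pairs $u\ne v$ with $\chi_0(u)=\chi_0(v)$.

Put $M_t=(\rho+\varepsilon)^t\Phi_0$, and assume inductively that $\Phi_s\le M_s$ for all $s\le t$. Every pair counted in $Z_t$ differs under $\chi_{j+1}$ and agrees under $\chi_j$ for some $j$. Let $s$ be the last step at which this $\chi_j$ was recomputed. Then $t-s<2^j$, and $\chi_{j+1}$ has not changed since. Moreover,
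$$W_t\le C^{2^j}W_s,\qquad\|W_s\|\le CM_s\le C\,2^{2^j}M_t.$$
Therefore
$$Z_t\le3CM_t\sum_{j\ge0}(2C/q)^{2^j}\le\varepsilon M_t$$
when $q$ is large enough in terms of $C$ and $\varepsilon$. It follows that $\Phi_{t+1}\le\rho M_t+\varepsilon M_t=M_{t+1}$. ∎

## 4. Clustering and network decomposition

**Proposition 6.** For $1/2\le\beta\le\log N$, an $\big(O(\log N/\beta),\,O(2^{4\beta}\log N)\big)$-clustering of $G$ can be computed in $O(\log^2N/\beta)$ rounds.

*Proof of Proposition 6 and Theorem 3.* Let $\sigma\in(0,1/3]$ be a small absolute constant, fixed below. Let $T=\lceil2000\,\sigma^{-2}\ln N\rceil$ and $R=\lceil2T/\beta\rceil+2$.

Every node $c$ holds a weight $x_c$, initially 1. Put $y_{uc}=x_c2^{-\beta\operatorname{dist}(u,c)}$ if $\operatorname{dist}(u,c)\le R$, and $y_{uc}=0$ otherwise. Define
$$\mu_{uc}=\frac{y_{uc}}{\sum_{c'}y_{uc'}},\qquad\varphi_u=\sum_c\mu_{uc}^{1/8},\qquad\nu_{uc}=\frac{\mu_{uc}^{1/8}}{\varphi_u}.$$
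Both $\mu_u$ and $\nu_u$ are probability vectors, and $1\le\varphi_u\le n$.

Initially every node is *active*. An active node $u$ is *ripe with center $c$* if $\mu_{uc}\ge2/3$. Each of the $T$ steps has two parts.

1. **Carve.** Each center $c$ gathers the subgraph induced by its ripe nodes, with weights $\varphi_u$, and performs sequential ball carving [LS93] on it. It picks a remaining node. In the remaining subgraph, it finds the least $k\ge0$ for which the radius-$(k+1)$ ball around that node weighs at most twice the radius-$k$ ball. The radius-$k$ ball *retires*, which means that its nodes stop being active. The whole radius-$(k+1)$ ball is removed from the subgraph. This repeats until the subgraph is empty.
2. **Perturb.** Every node $c$, active or not, replaces $x_c$ by $x_c(1+\sigma\xi_c)$.

In the carving, $k\le2\log n$, because every ball weighs between 1 and $n^2$. The balls retired by one center in one step are pairwise nonadjacent. At least half of the total weight of the ripe nodes retires.

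The weights $x_c$ stay in $[2^{-T},2^T]$. If $u$ is ripe with center $c$, then $y_{uc}\ge y_{uu}$, and so
$$\operatorname{dist}(u,c)\le2T/\beta\le R-2.\tag{1}$$

**All nodes retire.** Let $\Phi_t$ be the sum of $\varphi_u$ over the nodes that are active after $t$ steps. Put $g_u=\sum_c\mu_{uc}\xi_c$ and $s_u=\sum_c\nu_{uc}\xi_c$. Both lie in $[-1,1]$. The perturbation multiplies $\varphi_u$ by
$$\frac{\sum_c\nu_{uc}(1+\sigma\xi_c)^{1/8}}{(1+\sigma g_u)^{1/8}}
=\Big(1+\frac{\sigma s_u}8-\frac{7\sigma^2}{128}+O(\sigma^3)\Big)\Big(1-\frac{\sigma g_u}8+\frac{9\sigma^2g_u^2}{128}+O(\sigma^3)\Big).$$
The implied constants are absolute. So for some absolute constant $\kappa$, this factor is at most
$$P_u(\xi)=1+\frac\sigma8(s_u-g_u)+\frac{\sigma^2}{128}\big(9g_u^2-2s_ug_u-7\big)+\kappa\sigma^3.$$

Fix $\sigma$ so that $\kappa\sigma\le1/256$. We have
$$\mathbb Es_u=\mathbb Eg_u=0,\qquad\mathbb E[s_ug_u]\ge0,\qquad\mathbb Eg_u^2=\sum_c\mu_{uc}^2\le\max_c\mu_{uc}.$$
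If $u$ is active and not ripe, then $\mathbb Eg_u^2\le2/3$, so $\mathbb EP_u\le\rho:=1-\sigma^2/256$. If $u$ is ripe, then $\mathbb EP_u\le3/2$.

Let $Q_t=\sum_u\varphi_uP_u$, summed over the nodes that are still active after the carving. Half of the ripe weight has retired and $3/4\le\rho$, so condition (a) of Lemma 5 holds.

For the other conditions, take
$$W_t(c,c')=\sum_{u\text{ active after }t\text{ steps}}\varphi_u(\mu_{uc}+\nu_{uc})(\mu_{uc'}+\nu_{uc'}).$$
This matrix bounds the quadratic coefficients of $Q_t$ in absolute value, and $\|W_t\|=4\Phi_t$. In one step each of $\mu_{uc}$, $\nu_{uc}$ and $\varphi_u$ grows by a factor of at most 2, and no node becomes active again. Thus (b), (c) and (d) hold with $C=8$ and $r=2R$.

Lemma 5 with $\varepsilon=\sigma^2/512$ gives
$$\Phi_T\le(1-\sigma^2/512)^Tn^2<1$$
in $O(RT)=O(\log^2N/\beta)$ rounds. Since $\varphi_u\ge1$, every node has retired.

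**Structure of the output.** Suppose that $u$ and $u'$ are ripe in the same step with centers $c\ne c'$, and that $k=\operatorname{dist}(u,u')\le2$. By (1), both centers are within distance $R$ of both nodes. Hence
$$y_{uc'}\ge2^{-\beta k}y_{u'c'}\ge2^{1-\beta k}y_{u'c}\ge2^{1-2\beta k}y_{uc}.\tag{2}$$
Since $u$ is ripe, we also have
$$\sum_{c'\ne c}y_{uc'}\le y_{uc}/2.\tag{3}$$

Let a cluster consist of the nodes that retire in the same step with the same center, and let that center be its leader. By (2) and (3), a closed neighborhood meets at most $1+2^{4\beta-2}\le2^{4\beta}$ clusters from each step. Together with (1), this proves Proposition 6.

For Theorem 3, take $\beta=1/2$ and color each node by the step in which it retires. For $k=1$, inequality (2) contradicts (3). So adjacent nodes of the same color have the same center. The components of a color class are therefore exactly the carved balls, and each induces a subgraph of diameter at most $4\log n$. ∎

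## 5. Rounding inside clusters, and MIS

This section follows [GG23]. We include proofs because we need these particular forms of the statements.

Let $H$ be an induced subgraph with an $(r,B)$-clustering. The *items* are either the nodes of $H$ or the edges of $H$. An edge belongs to the cluster of its endpoint with the smaller identifier.

**Lemma 7.** Let $p$ assign a value in $[0,1]$ to each item, and let $0<\delta\le1$. Suppose each node $v$ of $H$ names at most two *test sets*, each consisting of neighbors of $v$ in $H$ or of edges of $H$ at $v$. Put $\eta=\delta/(5B\ln(8N))$. In $O(r)$ rounds one can compute $p'$ with values in $\{0\}\cup[\eta,1]$ such that every test set $A$ satisfies
$$|p'(A)-p(A)|\le p(A)/2+\delta.$$

*Proof.* Fix a cluster $X$ and consider the following random experiment. Keep the values that are at least $\eta$. Independently replace each smaller value $p_i$ by $\eta$ with probability $p_i/\eta$, and by 0 otherwise.

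For a test set $A$, put $a=p(A\cap X)/2+\delta/B$. The random part of $p'(A\cap X)$ has mean at most $2a$. By Fact C,
$$\Pr\big[|p'(A\cap X)-p(A\cap X)|\ge a\big]\le2e^{-a/(5\eta)}\le\frac1{4N}.$$
There are at most $2N$ test sets, so some outcome is good for all of them. The leader of $X$ finds such an outcome by exhaustive search. Each test set meets at most $B$ clusters, and summing over these clusters proves the claim. ∎

We use the following notation for the rest of the paper. Isolated nodes of $H$ are ignored. The number of edges of $H$ is $m$, and $d_v$ and $\Gamma(v)$ are the degree and the neighborhood of $v$ in $H$. Orient each edge toward the endpoint with the larger pair (degree, identifier), and let $\operatorname{Out}(v)$ be the set of out-neighbors of $v$. For $S\subseteq V(H)$, the set
$$I(S)=\{u\in S:\operatorname{Out}(u)\cap S=\emptyset\}$$
is independent.

Put $p_v=1/d_v$, so that $p(\operatorname{Out}(v))\le1$. For $\delta\le1/2$, Lemma 7 gives a vector $p'$ such that, for all $v$,
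$$p'(\operatorname{Out}(v))\le2,\qquad p'(\Gamma(v))\ge p(\Gamma(v))/2-\delta.\tag{4}$$

**Lemma 8.** In $O(r+\log^2(B\log N))$ rounds one can find an independent set of $H$ such that deleting it and its neighbors removes at least $m/800$ edges.

*Proof.* As in [Lub86, ABI86], call $v$ *good* if it has at least $d_v/3$ in-neighbors. Every other node has in-degree at most half its out-degree. So at most $m/2$ edges enter nodes that are not good, and $\sum_{v\text{ good}}d_v\ge m/2$.

A good node has $p(\Gamma(v))\ge1/3$. Use (4) with $\delta=1/24$, and for each good $v$ choose a minimal $A_v\subseteq\Gamma(v)$ with $p'(A_v)\ge1/8$. Then $p'(A_v)\le9/8$.

Let a random set $S$ contain each $u$ independently with probability $p'_u/16$. Define
$$\mathbf u=\sum_{v\text{ good}}d_v|S\cap A_v|,\qquad
\mathbf c=\sum_{v\text{ good}}d_v\sum_{u\in S\cap A_v}\big(|(S\cap A_v)\setminus\{u\}|+|S\cap\operatorname{Out}(u)|\big).$$
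Then $\bar{\mathbf u}\ge m/256$ and $\bar{\mathbf c}\le\bar{\mathbf u}/4$. Apply Fact A in $H^2$, restricted to the support of $p'$. It finds a set $S$ with $\mathbf u-\mathbf c\ge m/400$.

The contribution of $v$ to $\mathbf u-\mathbf c$ is at most $d_v$. It is positive only if $S\cap A_v$ is a single node and that node lies in $I(S)$. Thus the neighbors of $I(S)$ have total degree at least $m/400$, and at least $m/800$ edges are removed. ∎

*Proof of Theorem 4.* Apply Proposition 6 once with $\beta=\log^{1/3}N$. Then apply Lemma 8 $O(\log N)$ times, each time deleting the chosen nodes and their neighbors. No edge remains, and we add the remaining nodes to the independent set. The clustering takes $O(\log^{5/3}N)$ rounds, and each application of Lemma 8 takes $O(\log^{2/3}N)$ rounds. ∎

## 6. Two-ruling sets

### 6.1 Fast sampling with a small polynomial loss

**Lemma 9.** For every constant $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Let $L\ge1$ be an integer and let $1\le\lambda\le2^L$. Let $x\in\mathbb R_{\ge0}^V$ have all its nonzero entries at least $2^{-L}$. Some nodes $v$ are *targets*, and each target holds:

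- a weight $w_v\ge0$;
- a set $A_v$ with $x(A_v)\ge\lambda$;
- a polynomial $f_v$ that is a nonnegative combination of monomials $X_u$ and $X_uX_{u'}$ with $u\ne u'$.

Suppose that $A_v$ and the variables of $f_v$ lie within distance 3 of $v$. Put $f=\sum_vf_v$. Then in $O(L+\log\log N)$ rounds one can find $S\subseteq\operatorname{supp}x$ with
$$\sum_{v:\ A_v\cap S=\emptyset}w_v+f(\mathbf 1_S)\le C_\varepsilon2^{\varepsilon L}\Big(\frac1\lambda\sum_vw_v+f(x)\Big).$$

*Proof.* Call $u$ *frozen* once $x_u\ge1$. We run $T=90L$ steps. In each step, every unfrozen $x_u$ is multiplied by $1+\xi_u/2$. The output $S$ is the final set of frozen nodes.

If $A_v$ initially contains a frozen node, it will meet $S$, so we may set $w_v=0$. Otherwise we shrink $A_v$ so that $\lambda\le x(A_v)\le2\lambda$.

Let $h\ge1$ be a large constant and put $D_v=h+x(A_v)$. With $x$ denoting the current vector, define
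$$\Phi_t=f(x)+\sum_v\frac{w_v}{D_v}+2^{t/30-3L}\sum_vw_v\sum_{u\in A_v\text{ unfrozen}}\sqrt{x_u}.$$
We bound the next value of each of the three parts by a polynomial of degree at most 2 in $\xi$.

- The next value of $f(x)$ is such a polynomial, and its mean is $f(x)$.
- Each $D_v$ is multiplied by $1+g_v$, where $g_v=\sum_{u\in A_v\text{ unfrozen}}x_u\xi_u/(2D_v)$. Since $|g_v|\le1/2$, we have $1/(1+g_v)\le1-g_v+2g_v^2$. Unfrozen entries are less than 1, so $\mathbb Eg_v^2\le x(A_v)/(4D_v^2)\le1/(4h)$.
- On $\{-1,1\}$, the function $\sqrt{1+\xi_u/2}$ is affine, with mean $0.9659\ldots<2^{-1/30}$. Freezing only removes summands.

Let $Q_t$ be the sum of these bounds. Condition (a) of Lemma 5 holds with $\rho=1+1/h$.

Let $f_{uu'}$ be the coefficient of $X_uX_{u'}$ in $f$, and take
$$W_t(u,u')=x_ux_{u'}\Big(f_{uu'}+\sum_{v:\ u,u'\in A_v}\frac{w_v}{D_v^3}\Big).$$
This matrix bounds the quadratic coefficients of $Q_t$, and $\|W_t\|\le2\Phi_t$. In one step $x_u$ grows by a factor of at most $3/2$, and $D_v$ shrinks by a factor of at most 2. So (b), (c) and (d) hold with $C=18$ and $r=6$.

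Lemma 5, with error parameter $1/h$, now gives
$$\Phi_T\le(1+2/h)^{90L}\Phi_0\le2^{\varepsilon L}\Phi_0,$$
provided $h$ is large enough in terms of $\varepsilon$.

Initially $\sqrt{x_u}\le2^{L/2}x_u$ for every $u$. Also $2^{-5L/2}\cdot2\lambda\le2/\lambda$. Hence $\Phi_0\le f(x)+3\sum_vw_v/\lambda$ for the input vector $x$.

For the final vector we have $x\ge\mathbf 1_S$, so $f(x)\ge f(\mathbf 1_S)$. If $A_v\cap S=\emptyset$ and $z=x(A_v)$, then $v$ contributes at least
$$w_v\Big(\frac1{h+z}+z\Big)\ge\frac{w_v}{h+1}$$
to the last two parts of $\Phi_T$. The lemma follows with $C_\varepsilon=3(h+1)$. ∎

### 6.2 Dominate, or improve the clustering

For $U,I\subseteq V$, write $U_I=\{u\in U:\operatorname{dist}(u,I)>2\}$.

**Lemma 10.** Let $K\ge\log N$. Suppose that $H=G[U]$ has $m$ edges and a given $(1,K^{40})$-clustering. In $O(\log K)$ rounds one can compute

- an independent set $I\subseteq U$,
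- a set $U'\subseteq U_I$, and
- a $(1,K^{20})$-clustering of $G[U']$,

such that at most $m/K$ edges of $G[U_I]$ have an endpoint outside $U'$.

*Proof.* Note that $K$ is large because $N$ is. Isolated nodes of $H$ are left out of $U'$.

Let $p_v=1/d_v$, and compute $p'$ satisfying (4) with $\delta=K^{-10}$. Its nonzero entries are at least $K^{-50}/(5\ln(8N))\ge K^{-52}$. Extend $p'$ by zero to all of $V$.

We apply Lemma 9 twice, both times with $L=\lceil56\log K\rceil$, $\lambda=K^2$ and $\varepsilon=1/200$. The loss factor $C_\varepsilon2^{\varepsilon L}$ is then at most $\sqrt K$, and each application takes $O(\log K)$ rounds.

Let $\operatorname{Ball}(v)$ be the radius-2 ball around $v$ in $G$. A node $v$ of $H$ is *heavy* if $p'(\operatorname{Ball}(v))\ge K^6$, and *light* otherwise. A light node is *thin* if $p(\Gamma(v))<K^{-9}$, and *regular* otherwise.

**Step 1: dominate most heavy nodes.** Take $x=p'/K^4$, and let the targets be the heavy nodes. For a heavy $v$, set $w_v=d_v$ and choose $A_v\subseteq\operatorname{Ball}(v)\cap\operatorname{supp}x$ with $K^2\le x(A_v)\le2K^2$. Put
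$$f_v=d_v\sum_{u\in A_v}\ \sum_{u'\in\operatorname{Out}(u)}X_uX_{u'}.$$
By (4), $f(x)\le2m\cdot2K^2\cdot2K^{-4}=8m/K^2$. Also $\sum_vw_v/\lambda\le2m/K^2$.

Let $S$ be the output of Lemma 9, and set $I=I(S)$. If a heavy node $v$ lies in $U_I$, then either $A_v\cap S=\emptyset$ or $f_v(\mathbf 1_S)\ge d_v$. Hence the heavy nodes in $U_I$ have total degree at most $10mK^{-3/2}$.

**Step 2: few edges join thin nodes to light nodes.** By (4), every light node $v$ has $p(\Gamma(v))\le2(K^6+\delta)\le3K^6$. Let $F$ be the set of ordered adjacent pairs $(u,v)$ with $u$ thin and $v$ light. By the Cauchy–Schwarz inequality,
$$|F|^2\le\Big(\sum_{(u,v)\in F}\frac{d_u}{d_v}\Big)\Big(\sum_{(u,v)\in F}\frac{d_v}{d_u}\Big)
\le\Big(\sum_{u\text{ thin}}d_u\,p(\Gamma(u))\Big)\Big(\sum_{v\text{ light}}d_v\,p(\Gamma(v))\Big).$$
The right side is at most $2mK^{-9}\cdot6mK^6$. Thus $|F|\le4mK^{-3/2}$.

**Step 3: recluster most regular nodes.** Take $x=K^{12}p'$. For a regular node $v$, inequality (4) gives $p'(\Gamma(v))\ge K^{-9}/2-K^{-10}\ge K^{-10}$. So
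$$x(\Gamma(v))\ge K^2,\qquad x(\operatorname{Ball}(v))\le K^{18}.$$
Let the targets be the regular nodes, with
$$w_v=d_v,\qquad A_v=\Gamma(v),\qquad f_v=d_vK^{-20}\sum_{u\in\operatorname{Ball}(v)}X_u.$$
Then $f(x)\le2m/K^2$ and $\sum_vw_v/\lambda\le2m/K^2$.

Let $S'$ be the output of Lemma 9. A regular node $v$ *fails* if $\Gamma(v)\cap S'=\emptyset$ or $|\operatorname{Ball}(v)\cap S'|>K^{20}$. The failing nodes have total degree at most $4mK^{-3/2}$.

Let $U'$ consist of the regular nodes in $U_I$ that do not fail. Each of them chooses a neighbor in $S'$ as its leader, and the nodes with the same leader form a cluster. For $v\in U'$, every cluster that meets the closed neighborhood of $v$ has its leader in $\operatorname{Ball}(v)\cap S'$. So this is a $(1,K^{20})$-clustering of $G[U']$.

Finally, consider an edge of $G[U_I]$ with an endpoint outside $U'$. It has a heavy endpoint, or it joins a thin node to a light node, or it has a failing endpoint. There are at most $18mK^{-3/2}\le m/K$ such edges. ∎

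### 6.3 Proof of Theorem 1

Let $e(U)$ be the number of edges of $G[U]$. Put $K_j=(\log N)^{2^j}$ and $\delta_j=1/(2\sqrt{K_j})$. We define procedures $\mathrm{Rule}_j(U)$. Given a $(1,K_j^{40})$-clustering of $G[U]$, the procedure returns an independent set $I\subseteq U$ with
$$e(U_I)\le\delta_j\,e(U).$$

For $j=0$, apply Lemma 8 $O(\log\log N)$ times, each time deleting the chosen nodes and their neighbors. This takes $T_0=O((\log\log N)^3)$ rounds.

For $j\ge1$, apply Lemma 10 with $K=K_j$. It gives an independent set $I_0$ and a set $U'\subseteq U_{I_0}$. Since $K_j^{20}=K_{j-1}^{40}$, the new clustering is a valid input at level $j-1$ for every subset of $U'$. Compute
$$I_1=\mathrm{Rule}_{j-1}(U'),\qquad I_2=\mathrm{Rule}_{j-1}(U'_{I_1}),$$
and return $I=I_0\cup I_1\cup I_2$.

The set $I$ is independent, because each part has distance more than 2 from the earlier parts. An edge of $G[U_I]$ either has an endpoint outside $U'$ or survives both recursive calls. Therefore
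$$e(U_I)\le\Big(\frac1{K_j}+\delta_{j-1}^2\Big)e(U)=\Big(\frac1{K_j}+\frac1{4\sqrt{K_j}}\Big)e(U)\le\delta_j\,e(U).$$

The running times satisfy $T_j\le2T_{j-1}+O(2^j\log\log N)$. Let $J$ be least with $K_J\ge N^4$. Then $2^J=O(\log N/\log\log N)$, and
$$T_J=O\big(2^J(T_0+J\log\log N)\big)=O\big(\log N\,(\log\log N)^2\big).$$

Run $\mathrm{Rule}_J(V)$ with the clustering into singletons. Its output satisfies $e(V_I)\le\delta_JN^2<1$. So $V_I$ is independent, and $I\cup V_I$ is a 2-ruling set. ∎

## 7. Matching

Let $E_v$ be the set of edges at $v$. A *fractional matching* is a vector $x\ge0$ on the edges whose *loads* $x(E_v)$ are all at most 1.

Given edge weights $w_e\ge0$, put $E_v^\theta=\{e\in E_v:w_e>\theta\}$. For any real vector $z$ on the edges, define
$$\operatorname{val}(z)=\sum_ew_ez_e,$$
$$\operatorname{con}(z)=\sum_v\int_0^\infty z(E_v^\theta)^2\,d\theta=\sum_v\ \sum_{e,e'\in E_v}\min(w_e,w_{e'})\,z_ez_{e'}.$$
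The last sum is over ordered pairs and includes $e=e'$.

### 7.1 One halving step with quadratic loss

**Lemma 11.** Let the graph be bipartite. Let $x\ge0$ be a vector on its edges, let $q>0$ and $a,b\ge0$, and let $t\ge2$ be an integer. In $O(t\log t\,(\log t+\log^*N))$ rounds one can replace each entry equal to $q$ by 0 or $2q$, so that the resulting vector $x'$ satisfies
$$a\operatorname{val}(x')-b\operatorname{con}(x')\ge(a-20bq)\operatorname{val}(x)-b\Big(1+\frac4{t^2}\Big)\operatorname{con}(x).$$

*Proof.* Call an edge *moving* if its value is $q$. The moving edges have total weight at most $\operatorname{val}(x)/q$.

**Links.** Each node sorts its moving edges by decreasing weight. It pairs the first with the second, the third with the fourth, and so on. Such a pair $\ell$ is a *link* at that node, and $w_\ell$ denotes the smaller of its two weights.

Each moving edge lies in at most one link at each endpoint. So the links join the moving edges into paths and cycles. Consecutive links lie on opposite sides of the bipartition, so all the cycles are even. Also $\sum_\ell w_\ell\le\operatorname{val}(x)/q$, since $w_\ell$ is at most the average of its two weights.

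**Windows.** A *window* is a set of $t$ consecutive links. Join two windows if they share a link. In this graph, a radius-$k$ ball covers at most $(2k+1)t$ links, so it contains at most $2k+1$ disjoint windows. A window can be named by two of its links, and one round on the window graph costs $O(t)$ rounds. By Fact B, we find a maximal family of disjoint windows in $O(t\log^*N)$ rounds.

We will cut one link in each chosen window. By maximality, any $3t$ consecutive links contain a chosen window, namely one that meets the middle $t$ links. So every resulting piece is a path or an even cycle with fewer than $3t$ links.

**Spreading the cuts.** Let $k_v(\theta)$ be the number of cut links at $v$ with $w_\ell>\theta$. Put
$$Z=\sum_v\int_0^\infty k_v(\theta)^2\,d\theta=\sum_v\ \sum_{\ell,\ell'\text{ cut at }v}\min(w_\ell,w_{\ell'}).$$

Suppose each chosen window picks its cut uniformly and independently. Two distinct links are then both cut with probability at most $1/t^2$. The number of links at $v$ with $w_\ell>\theta$ is at most $x(E_v^\theta)/(2q)$. Treating the terms with $\ell=\ell'$ separately, we get
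$$\mathbb EZ\le\frac{\operatorname{val}(x)}q+\frac{\operatorname{con}(x)}{4q^2t^2}.$$

Each term of $Z$ depends on at most two windows, and these have links at a common node. Apply Fact A to the chosen windows, with cost $Z$ and $\eta=1/t$. Within the stated number of rounds, it finds cuts with
$$Z\le\frac{2\operatorname{val}(x)}q+\frac{\operatorname{con}(x)}{2q^2t^2}.\tag{5}$$

**Choosing signs.** Let $F=a\operatorname{val}-b\operatorname{con}$. We set $x'=x+\zeta$, where $\zeta$ alternates between $+q$ and $-q$ along each piece and vanishes on the edges that are not moving.

Each piece has two such patterns, and they are negatives of each other. In $O(t)$ rounds, each piece chooses a pattern whose inner product with $\nabla F(x)$ is nonnegative. Then
$$F(x')=F(x)+\langle\nabla F(x),\zeta\rangle-b\operatorname{con}(\zeta)\ge F(x)-b\operatorname{con}(\zeta).\tag{6}$$

The moving edges in $E_v^\theta$ form a prefix of the sorted list at $v$. This prefix consists of whole links and at most one further edge. An uncut link contributes zero to $\zeta(E_v^\theta)$. Let $i_v(\theta)$ be 1 if the prefix is nonempty, and 0 otherwise. Then
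$$\zeta(E_v^\theta)^2\le q^2\big(2k_v(\theta)+i_v(\theta)\big)^2\le8q^2k_v(\theta)^2+2q^2i_v(\theta).$$

The integral of $i_v$ is the largest weight of a moving edge at $v$. These integrals sum to at most $2\operatorname{val}(x)/q$. Using (5),
$$\operatorname{con}(\zeta)\le8q^2Z+4q\operatorname{val}(x)\le20q\operatorname{val}(x)+\frac4{t^2}\operatorname{con}(x).$$
Substituting this into (6) proves the lemma. ∎

### 7.2 Rounding a fractional matching

**Proposition 12.** Let $L\ge2$ be an integer, and let $x$ be a fractional matching in any graph, with all nonzero values at least $2^{-L}$. A matching of weight at least $\operatorname{val}(x)/600$ can be computed in $O(L^{3/2}\log L\,(\log L+\log^*N))$ rounds.

*Proof.* Round each nonzero value down to a power of two and divide it by 32. Pass to the bipartite double cover, where both copies of an edge receive its value and its weight. Call the resulting vector $\tilde x$.

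The nonzero values of $\tilde x$ are powers of two in $[2^{-L-5},1/32]$, and its loads are at most $1/32$. Hence
$$\operatorname{val}(\tilde x)\ge\operatorname{val}(x)/32,\qquad\operatorname{con}(\tilde x)\le\operatorname{val}(\tilde x)/16.$$

Let $t=\lceil2\sqrt L\rceil$. Set $a_7=b_7=1$, and for $8\le i\le L+5$ define
$$a_i=a_{i-1}-20\,b_{i-1}2^{-i},\qquad b_i=(1+4/t^2)\,b_{i-1}.$$
Then $b_i\le(1+1/L)^L<3$ and $a_i\ge1-60/128>1/2$.

For $i=L+5,L+4,\dots,8$, apply Lemma 11 with $q=2^{-i}$ and $(a,b)=(a_{i-1},b_{i-1})$. The final vector $z$ has its nonzero values in $[2^{-7},1/32]$. The inequalities of the lemma chain together to give
$$\operatorname{val}(z)-\operatorname{con}(z)\ge a_{L+5}\operatorname{val}(\tilde x)-b_{L+5}\operatorname{con}(\tilde x)\ge\Big(\frac12-\frac3{16}\Big)\operatorname{val}(\tilde x)\ge\frac{\operatorname{val}(x)}{128}.$$

Return to the original graph, and let $y_e$ be the average of $z$ over the two copies of $e$. Then $\operatorname{val}(y)=\operatorname{val}(z)/2$. Each $y(E_v^\theta)$ is the average of the corresponding sums at the two copies of $v$. By convexity, $\operatorname{con}(y)\le\operatorname{con}(z)/2$. Thus
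$$\operatorname{val}(y)-\operatorname{con}(y)\ge\operatorname{val}(x)/256.$$

Now apply Fact A to the line graph of the support of $y$, marking each edge $e$ with probability $y_e\in[2^{-8},1/32]$. The utility is the total weight of the marked edges. The cost is the sum of $\min(w_e,w_{e'})$ over unordered pairs of adjacent marked edges. Here $\bar{\mathbf u}=\operatorname{val}(y)$ and $\bar{\mathbf c}\le\operatorname{con}(y)/2\le\operatorname{val}(y)/2$.

In $O(\log^*N)$ rounds we obtain $\mathbf u-\mathbf c\ge0.45\operatorname{val}(y)\ge\operatorname{val}(x)/600$. Delete the lighter edge of every adjacent marked pair, breaking ties by identifiers. What remains is a matching of weight at least $\mathbf u-\mathbf c$. ∎

### 7.3 Proof of Theorem 2

**Maximal matching.** Compute the clustering of Proposition 6 once, with
$$\beta=\frac{\log^{2/5}N}{(\log\log N)^{4/5}}.$$
Then repeat the following iteration on the subgraph $H$ induced by the unmatched nodes.

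For each edge $e=uv$ of $H$, set $w_e=d_u+d_v$ and $x_e=1/w_e$. Then $x$ is a fractional matching with
$$\operatorname{val}(x)=\sum_vd_v\,x(E_v)=m.$$
Apply Lemma 7 with the test sets $E_v$ and $\delta=1/8$. The result $x'$ has loads less than 2, and
$$\operatorname{val}(x')=\sum_vd_v\,x'(E_v)\ge\frac m2-\frac{2m}8=\frac m4.$$

So $x'/2$ is a fractional matching of value at least $m/8$. Its nonzero entries are at least $2^{-L}$ for some $L=O(\beta+\log\log N)=O(\beta)$. Proposition 12 gives a matching of weight $\Omega(m)$. This weight equals the total degree of the matched nodes, so deleting those nodes removes $\Omega(m)$ edges.

After $O(\log N)$ iterations no edge remains, and the union of the matchings is maximal. The total number of rounds is
$$O\Big(\frac{\log^2N}\beta+\log N\cdot\beta^{3/2}(\log\log N)^2\Big)=O\big(\log^{8/5}N\,(\log\log N)^{4/5}\big).$$

**Approximate maximum matching.** We compute a fractional matching by the standard doubling procedure. Start with $x_e=1/N$ on every edge. For $\lceil\log N\rceil$ rounds, double every edge whose endpoints both have load less than $1/2$. The result is a fractional matching, and the nodes with load at least $1/2$ form a vertex cover $X$.

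Apply Proposition 6 with $\beta=\log^{4/5}N$, and then Lemma 7 with the test sets $E_v$ and $\delta=1/8$. In the resulting vector $x'$, all loads are less than 2, and each node of $X$ has load at least $1/8$. Hence $\sum_ex'_e\ge|X|/16$.

Proposition 12, applied to $x'/2$ with unit weights, gives a matching of size $\Omega(|X|)$. No matching has more than $|X|$ edges, so this is a constant-factor approximation. The number of rounds is $\tilde O(\log^2N/\beta+\beta^{3/2})=\tilde O(\log^{6/5}N)$. ∎
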